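\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}

\title{Quasi-isometry and direct products: a periodic example}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $p\geq1$ we construct a finitely presented group $G$ such that
$G\times\Z^k$ and $G\times\Z^l$ are quasi-isometric precisely when
$k\equiv l\pmod p$. So a finitely presented group can be quasi-isometric
to its product with $\Z$, and the quasi-isometric versions of Kaplansky's
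first two test problems have negative answers, even for finitely
presented groups.
\end{abstract}

\maketitle

\section{History and introduction}

Kaplansky's test problems~\cite{kaplansky} measure how well direct
decompositions behave. Are two objects isomorphic if each is a direct
factor of the other? Is an object determined by its square? Can a factor
$\Z$ be cancelled? For abelian groups, S\k{a}siada~\cite{sasiada} and
J\'onsson~\cite{jonsson} answered the first two negatively, while
Cohn~\cite{cohn} and Walker~\cite{walker} answered the third positively.

An object that absorbs two copies of a factor, but not one copy, refutes
the first two statements at once. Eklof and Shelah~\cite{eklof_shelah}
found an abelian group that does this with the factor $\Z$, and
Rickard~\cite{rickard} gave a much simpler one. Gowers and
Maurey~\cite{gowers_maurey} found a Banach space that does it with a
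one-dimensional factor. Among finitely generated groups, Tyrer
Jones~\cite{tyrer_jones} found one that is isomorphic to its cube and not
to its square.

The same three questions can be asked about finitely generated groups up
to quasi-isometry. Algebraic counterexamples do not answer them, since
the groups must now be told apart by their geometry. Kapovich, Kleiner
and Leeb~\cite{kkl} proved that quasi-isometries preserve the
non-Euclidean factors of a large class of products. Some hypothesis is
needed for uniqueness of factors, as Grigorchuk's
group~\cite{grigorchuk} is commensurable with its square. As far as we
know, all three questions have remained open in general.

Even absorbing $\Z$ is difficult for a finitely presented group. Bridson
asked whether Thompson's group $F$ is quasi-isometric to $F\times\Z$
(see~\cite{burillo,cleary_taback}). Burillo~\cite{burillo} showed in 1999
that $F\times\Z$ embeds quasi-isometrically in $F$, and
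Kodama~\cite{kodama} has recently shown that it is a quasi-retract of
$F$. We know of no earlier example of a finitely presented group $G$ that
is quasi-isometric to $G\times\Z^k$ for some $k>0$.

Here we construct such groups, and show that the least such $k$ can be
any positive integer. This answers the first two test problems for
quasi-isometry. We do not settle the third, or Bridson's question for $F$
itself.

Our group has a central subgroup $\Z^p\oplus\Z^p\oplus\cdots$, and a
bi-Lipschitz map shifts the summands along. Different directions in the
$n$th summand become short at different scales, and this prevents a
quasi-isometry from shifting by a fraction of a summand.

Several ingredients have precedents. The building blocks are two-variable
versions of the labelled Thompson groups of~\cite{nekrashevych,wwzz}. As
in Abels's group~\cite{abels}, infinitely many elements are made central
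by giving each of them several expressions. Splitting off a central
subgroup up to quasi-isometry goes back to Gersten~\cite{gersten}; see
also~\cite{frigerio_sisto}. Invariant measures on Gromov's space of
quasi-isometries were used by Shalom~\cite{shalom}. The last step, in
which a map is shown to respect a hidden scalar structure up to a small
error and a dimension is then counted, has the same form as the arguments
of~\cite{gowers_maurey} and~\cite{rickard}.

\section{The main theorem}
\label{sec:main}

We write $\sim$ for quasi-isometry, $|g|$ for word length, and
$|\cdot|_1$ for the $\ell^1$-norm of a vector or the corresponding norm
of a matrix. A $\Gamma$-group is a group on which $\Gamma$ acts by
automorphisms. Except where it is fixed by a hypothesis, $K$ denotes a
constant that may grow from one occurrence to the next.

\begin{thm}\label{thm:main}
For every $p\geq1$ there is a finitely presented group $G$ such that $G$
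is bi-Lipschitz equivalent to $G\times\Z^p$, and
$G\times\Z^k\sim G\times\Z^l$ only if $k\equiv l\pmod p$.
\end{thm}

We construct $G$ first. The bi-Lipschitz equivalence is
Proposition~\ref{prop:absorb}, and the rest of the section proves the
second assertion.

\subsection{Labelled groups}

Let $X=\{0,1\}^{\mathbb N}$ and $o=000\cdots\in X$. Thompson's group $V$
consists of the homeomorphisms of $X$ that locally replace one prefix by
another. It is finitely presented~\cite{cfp} and has solvable word
problem.

An \emph{interval} is a map $I:X\to X$ of the form $x\mapsto g(0x)$ with
$g\in V$. Set-theoretic language applied to intervals refers to their
images. A nonempty binary word $\mathbf u$ gives the interval
$[\mathbf u]:x\mapsto\mathbf ux$. The \emph{halves} $I0$ and $I1$ of $I$
are $x\mapsto I(0x)$ and $x\mapsto I(1x)$. Intervals are
\emph{separated} if they are pairwise disjoint and do not cover $X$. The
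group $V$ is transitive on separated tuples of each length, and the
stabilizer of an interval is isomorphic to $V$. If $I,J$ are separated,
then $I\vee J$ denotes the interval with halves $I$ and $J$.

Let $L$ be a group with endomorphisms
$\varphi_0,\varphi_1,\psi_0,\psi_1$ such that each $\varphi_i$ commutes
with each $\psi_j$. Let $\hat L$ be the group generated by symbols
$x(I,J)$, for $x\in L$ and intervals $I,J$, with these relations:
\begin{enumerate}[label=(L\arabic*)]
\item $x\mapsto x(I,J)$ is a homomorphism;
\item $x(I,J)$ commutes with $y(I',J')$ if $I\times J$ and $I'\times J'$
  are disjoint;
\item $x(I,J)=(\varphi_0x)(I0,J)\,(\varphi_1x)(I1,J)
  =(\psi_0x)(I,J0)\,(\psi_1x)(I,J1)$.
\end{enumerate}
It is a $V\times V$-group. Subdividing by (L3) identifies $\hat L$ with
the direct limit of the groups $L^{\{0,1\}^N\times\{0,1\}^N}$. Thus an
element is a square grid with a label from $L$ in each cell, and the four
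endomorphisms say how labels change when the grid is refined. Call an
invariant subgroup of $L$ \emph{cofinal} if it contains all the labels of
any given element once the grid is fine enough. Passing to a cofinal
subgroup does not change $\hat L$.

If $\psi_0$ and $\psi_1$ fix $x$, then $x(I,X):=x(I,[0])\,x(I,[1])$ is
fixed by the second factor $V$. We define $x(X,J)$ and $x(X,X)$
similarly.

Now let $U$ be a free group of finite rank, $T$ an automorphism of $U$,
and $\pi:U\to\bar U$ the retraction that kills some subset of the basis
and fixes the rest. Let $L$ be the free product, over $n\in\Z$, of copies
$c_n^\pm(U)$, $b_n^\pm(U)$ of $U$ and copies $a_n^\pm(\bar U)$,
$z_n(\bar U)$ of $\bar U$, with the following endomorphisms.
\[
\begin{array}{c|cccc}
x&\varphi_0x&\varphi_1x&\psi_0x&\psi_1x\\ \hline
c_n^\pm(u)&b_n^\pm(u)&c_{n\pm1}^\pm(u)&a_n^\pm(\pi u)&c_{n\pm1}^\pm(Tu)\\
b_n^\pm(u)&x&x&z_n(\pi u)&b_{n\pm1}^\pm(Tu)\\
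a_n^\pm(v)&z_n(v)&a_{n\pm1}^\pm(v)&x&x\\
z_n(v)&x&x&x&x
\end{array}
\]
So $c_n^\pm(u)$ produces the label $z_{n\pm(j'+j)}(\pi T^ju)$ on the
subcell with address $(1^{j'}0,1^j0)$. For each $s\in\Z$, the subgroup
$L_s$ generated by all the $z_n$, the labels with sign $+$ and $n>s$, and
the labels with sign $-$ and $n\leq s$, is cofinal.

Put $H(T,\pi)=\hat L\rtimes(V\times V)$. Let $\cA$ be the subgroup of
$\hat L$ generated by the $a_n^\pm(v)(I,X)$ and $z_n(v)(I,X)$, and $\cB$
the one generated by the $b_n^\pm(u)(X,J)$ and $z_n(v)(X,J)$. Put
$A=\cA\rtimes(V\times1)$ and $B=\cB\rtimes(1\times V)$. Both contain the
\emph{constants} $z_n(v)(X,X)$.

\begin{lemma}\label{lem:fp}
$H(T,\pi)$ is finitely presented, and $A$ and $B$ are finitely generated.
\end{lemma}

\begin{proof}
A \emph{family} in a $V$-group is an equivariant map $I\mapsto x(I)$ from
intervals to the group. Families $x,y$ are \emph{compatible} if $x(I)$
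commutes with $y(I')$ whenever $I,I'$ are separated. A family $x$
\emph{splits} if there are families $x_0,x_1$, its \emph{parts}, which are
compatible with themselves and each other and satisfy
\[
x(I)=x_0(I0)\,x_1(I1),\qquad x_0(I)=x_0(I0)\,x_0(I1).
\]
In that case, for separated $I,M,M'$,
\begin{equation}\label{eq:parts}
\begin{split}
x_0(I)&=x((M'\vee I)\vee M)\,x(M'\vee M)^{-1},\\
x_1(I)&=x_0(M)^{-1}\,x(M\vee I).
\end{split}
\end{equation}
So the parts are unique, and their values lie in the group generated by
the values of $x$. Since $L_0$ is cofinal and each $\pi T^j$ is onto, it
follows that $\cA$ is generated by the values of $a_1^+$ and $a_0^-$, and
$\cB$ by those of $b_1^+$ and $b_0^-$. Hence $A$ and $B$ are finitely
generated.

By \eqref{eq:parts}, $x_0(I)$ and $x_1(I)$ are words in the values of $x$
on subintervals of $I\cup M\cup M'$. As $M$ and $M'$ can be chosen
freely, we have:
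\begin{itemize}
\item[($*$)] The parts of $x$ are compatible with every family that is
  compatible with $x$.
\end{itemize}
Consequently a word in pairwise compatible split families splits, and its
parts are the same word in their parts.

Splitting is a finite condition. Fix $I,M,M'$ and use \eqref{eq:parts} to
define $x_0(I)$ and $x_1(I)$. We need these elements to be fixed by the
finitely many generators of the stabilizer of $I$, and by transitivity we
need just one instance of each remaining condition. So there is a finite
set $\cF$ of intervals such that splitting is expressed by the triviality
of finitely many words in $\{x(I'):I'\in\cF\}$, and such that $x_0(I)$
and $x_1(I)$ are words in the same elements. We may assume that $\cF$
contains a separated pair.

Next consider \emph{double families} in a $V\times V$-group, that is,
equivariant maps $(I,J)\mapsto x(I,J)$. Call $x,y$ compatible if
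$x(\cdot,J)$ and $y(\cdot,J')$ are compatible for all $J,J'\in\cF$, and
the same holds with the variables interchanged. Write $\varphi_ix$ for
the parts of $x$ in the first variable and $\psi_jx$ for those in the
second, when they exist. Call a homomorphism $c$ from $U$ to the group of
double families \emph{good} if the $c(u)$ are all compatible, split in
both variables, and satisfy
\begin{equation}\label{eq:good}
\psi_1c(u)=\varphi_1c(Tu),\qquad \psi_0c(u)=\psi_0c(\pi u).
\end{equation}
It suffices to check this on a basis of $U$, so goodness is expressed by
finitely many relations.

Let $c$ be good and $x=c(u)$. For a word $r$ in symbols indexed by $\cF$,
let $r(x)$ be the family $J\mapsto r(x(I',J):I'\in\cF)$. It splits, with
parts $r(\psi_0x)$ and $r(\psi_1x)$. If $r$ is one of the words that
express splitting, then $r(x)$ is trivial, and so are its parts. Hence
$\psi_jx$ splits in the first variable. Taking $r$ to be the word for a
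part shows that $\varphi_ix$ splits in the second variable and that
\begin{equation}\label{eq:interchange}
\psi_j\varphi_ix=\varphi_i\psi_jx.
\end{equation}
It follows that $\varphi_1c=\psi_1cT^{-1}$ is again good. Indeed, its two
expressions show that it splits in both variables and, by ($*$), that its
values are compatible, and \eqref{eq:good} for it follows from
\eqref{eq:interchange}.

Let $\tilde H$ be the group generated by $V\times V$ and two good
homomorphisms $c_1^+$ and $c_0^-$, with the further relations that the
values of these and of their parts $\varphi_0$ and $\psi_0$ are all
compatible. A double family is given by one element commuting with a
finitely generated stabilizer, so $\tilde H$ is finitely presented. Its
relations hold in $H(T,\pi)$. In $\tilde H$ define, for the indices
occurring in $L_0$,
\[
c^\pm_{n\pm1}=\varphi_1c_n^\pm,\quad b_n^\pm=\varphi_0c_n^\pm,\quad
a_n^\pm\pi=\psi_0c_n^\pm,\quad z_n\pi=\varphi_0\psi_0c_n^\pm.
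\]
These map to the families of the same names in $H(T,\pi)$. Extend them to
$L_0$ by (L1). Relation (L3) holds on each free factor, by
\eqref{eq:good} and \eqref{eq:interchange}. In the first variable, each of
the families just defined is an iterated part of a value of $c_1^+$,
$c_0^-$, $a_1^+$ or $a_0^-$. In the second variable the same is true with
$b$ in place of $a$. So ($*$) gives (L2) whenever, in each variable, the
two intervals are equal or separated. This gives (L3) on all of $L_0$,
and then (L2) in general by subdivision. We obtain an inverse to
$\tilde H\to H(T,\pi)$.
\end{proof}

\subsection{The group}

Fix $p\geq1$. Put $w=p+2$, and $q_i=w+1-i$ for $0\leq i\leq w$. Let $U_0$
be free on $e_1,\dots,e_p$. We use the same letter for an element of
$U_0$ and its image in $\Z^p$. Put
\[
S_0=S_w=\{e_1,\dots,e_p\},\quad S_i=\{e_i\}\ \ (1\leq i\leq p),\quad
S_{p+1}=\{e_1\cdots e_p\}.
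\]

For $0\leq i\leq w$, define $H_i=H(T,\pi)$ as follows. Form $U$ by
adjoining to $U_0$ free generators $u_{v,k}$, for $v\in S_i$ and
$1\leq k\leq i$, and put $u_{v,0}=v$. Let $\pi:U\to U_0$ kill the new
generators. Let $T$ fix $U_0$ and send $u_{v,k}$ to $u_{v,k}u_{v,k-1}$.
Then
\begin{equation}\label{eq:binomial}
\pi T^ju_{v,k}=v^{\binom jk}.
\end{equation}

We need one more group of this kind. Let $U_0'$ be a copy of $U_0$, and
take $U=\bar U=U_0*U_0'$ and $T=\pi=\mathrm{id}$. For $s\in\{0,1\}$, let
$O_s$ be the quotient of $H(\mathrm{id},\mathrm{id})$ by the normal
closure of all the elements
\begin{equation}\label{eq:killed}
b_s^-(v)(X,J),\qquad b_{s+1}^+(v')(X,J),\qquad a_n^\pm(v')(I,X)
\end{equation}
with $v\in U_0$ and $v'\in U_0'$. By \eqref{eq:parts} this also kills the
iterated parts of these families. In the third family only $a_1^+$ and
$a_0^-$ are needed, so $O_s$ is finitely presented.

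The different scales come from distorting $V$. We use the following
theorem of Olshanskii~\cite{olshanskii}; see
also~\cite[Section~1.3]{olshanskii_sapir}. \emph{Let $\ell$ be a
computable, symmetric, subadditive function from a finitely generated
group to $\mathbb N$, which vanishes exactly at $1$, and such that
$\#\{\ell\leq r\}$ grows at most exponentially. Then the group embeds in a
finitely presented group whose word length restricts to $\ell$, up to
multiplicative constants.}

Let $g_0\in V$ fix $[0]$ pointwise and replace the prefixes $100$, $101$,
$11$ by $10$, $110$, $111$ respectively. Let $\ell_i$ be the weighted word
length on $V$ in which a finite generating set has weight $1$ and
$g_0^{\pm n}$ has weight $\lceil n^{1/q_i}\rceil$. There are polynomially
many generators of each weight, so the theorem applies. Let
$\Gamma_i\geq V$ be the resulting finitely presented group. Put
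$\Gamma_{w+1}=V$ and $q_{w+1}=1$.

The \emph{depth} of an eventually zero point of $X$ is the position of
its last $1$, or zero for $o$. Each element of $V$ increases depth by a
bounded amount, so $go$ has depth at most $K\ell_i(g)^{q_i}$. Choose a
shortest element $\gamma$ in each coset $V\gamma\subseteq\Gamma_i$, and
put $\kappa_i(g\gamma)=go$. Since $|g|\leq2|g\gamma|$ in $\Gamma_i$, this
defines a $V$-equivariant map $\kappa_i:\Gamma_i\to X$ such that
\begin{equation}\label{eq:depth}
\operatorname{depth}\kappa_i(\gamma)\leq K|\gamma|^{q_i}
\qquad(\gamma\in\Gamma_i,\ 0\leq i\leq w+1).
\end{equation}

Let $\Lambda$ and $\Lambda'$ be free groups of rank two. For
$s\in\{0,1\}$ put $H_{w+1}=O_s$, and let $G_s$ be generated by $\Lambda$,
$\Lambda'$ and the groups $H_i$ and $\Gamma_i$ for $0\leq i\leq w+1$,
subject to the following relations.
\begin{enumerate}[label=(G\arabic*)]
\item The first factors $V$ of all the $H_i$ are identified, and so are
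  their elements $a_n^\pm(v)(I,X)$ for $v\in U_0$. The second factor $V$
  of $H_i$ is identified with $V\leq\Gamma_i$.
\item The image $A$ of the subgroup $A\leq H_0$ commutes with every
  $\Gamma_i$.
\item For $i\in\{0,1\}$, the image $B_i$ of the subgroup $B\leq H_i$
  commutes with $H_j$ for all $j\neq i$.
\item $\Lambda$ commutes with $A$, $\Lambda'$ commutes with $B_0$, and
  $\Lambda$ commutes with $\Lambda'$.
\end{enumerate}
By Lemma~\ref{lem:fp} and its proof, $G_s$ is finitely presented.
Increasing the index $n$ of every label by one gives an isomorphism
$G_0\cong G_1$. Our group is $G=G_0$.

For $v\in U_0$, (G1) and \eqref{eq:parts} identify the constants
$z_n(v)(X,X)$ of the various $H_i$. The resulting element, which we write
simply as $z_n(v)$, lies in $A$, $B_0$ and $B_1$. It is therefore central.
It is trivial for $n\leq s$, by \eqref{eq:killed}. Let $Z\leq G$ be the
subgroup generated by these elements, written additively when convenient,
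and put $Z_n=z_n(\Z^p)$.

Let $\cH_i$ be the kernel of $H_i\to V\times V$. Deleting the generators
of the $\cH_i$, and all relations involving them, leaves a presentation
of a group $\Gamma$, and $G_s=\cM_s\rtimes\Gamma$. Here $\cM_s$ is the
$\Gamma$-group generated by the $\cH_i$, subject to the given actions of
$V\times V$ and to those relations in (G1)--(G4) that involve the
$\cH_i$. So we can define a homomorphism on $\cM_s$ by giving the images
of the elements $\gamma\cdot x$, for $\gamma\in\Gamma$ and $x\in\cH_i$,
and checking the $\Gamma$-translates of these relations. Killing
$\Lambda$ and $\Lambda'$ gives a homomorphism
\[
\Gamma\to V\times\Gamma_0\times\dots\times\Gamma_{w+1},\qquad
\gamma\mapsto(\gamma_*,\gamma_0,\dots,\gamma_{w+1}).
\]

We generate $G$ by finite generating sets of $V$ and the $\Gamma_i$,
bases of $\Lambda$ and $\Lambda'$, and the elements $c_1^+(u)([1],[1])$
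and $c_0^-(u)([1],[1])$ of each $H_i$, where $u$ runs over the basis of
$U$. For $0\leq i\leq w$, a \emph{term of level $i$ and index $m$} is an
element $z_m(tv)$ with $m\geq1$, $v\in S_i$ and $|t|\leq m^i$.

\begin{lemma}\label{lem:centre}
\begin{enumerate}[label=\textup{(\alph*)}]
\item $Z=\bigoplus_{n\geq1}Z_n$ with $Z_n\cong\Z^p$, and $A\cap B_0=Z$.
\item There is a homomorphism $\varepsilon:\cM_0\to Z$ that is the
  identity on $Z$ and has the following property. If $x\in\cM_0$ is one of
  the generators, $r\geq1$, and $\gamma\in\Gamma$ has length at most $r$,
  then $\varepsilon(\gamma\cdot x)$ is a term of some level $i$ and of
  index at most $Kr^{q_i}$. Hence an element of $Z$ of length $r$ is a sum
  of at most $r$ such terms.
\item For $v\in S_i$ and $n,N\geq1$,
  $\bigl|z_n\bigl(N\binom{n-1}{i}v\bigr)\bigr|\leq K(N+n^{1/q_i})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\leq w$, the group $\cA\leq H_i$ is the one-variable direct limit
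formed from the labels $a_n^\pm(U_0)$ and $z_n(U_0)$, so it does not
depend on $i$. Let $\bar\cA$ be the quotient in which the constants are
made central and those with $n\leq0$ are killed. The map $\cA\to G$
factors through $\bar\cA$.

Let $y\in X$ be eventually zero. On a fine enough grid, the labels of a
given element of $\hat L$ in the row meeting $X\times\{y\}$ involve only
the $a_n^\pm$ and $z_n$. Reading off this row defines a homomorphism
$\rho_y:\cH_i\to\bar\cA$. For $i=w+1$ we first erase the labels from
$U_0'$; the elements \eqref{eq:killed} then go to $1$. We have
$\rho_y((g,h)x)=g\rho_{h^{-1}y}(x)$. Moreover, $\rho_y$ restricts to the
quotient map on $\cA$, and it sends $\cB$ to constants. Define
\[
\rho:\cM_0\to\bar\cA,\qquad
\rho(\gamma\cdot x)=\gamma_*\,\rho_{\kappa_i(\gamma_i^{-1})}(x)
\quad(x\in\cH_i).
\]
This respects the actions of $V\times V$, because $\kappa_i$ is
equivariant. The right hand side depends on $\gamma$ only through
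$\gamma_*$ and $\gamma_i$. For $x\in\cA$ it equals $\gamma_*x$. For
$x\in\cB$ it is central and independent of $\gamma_*$. So (G1)--(G4) are
respected as well.

Reading the label at $o$, abelianizing, and discarding the indices
$n\leq0$ gives a homomorphism $\bar\cA\to\bigoplus_{n\geq1}\Z^p$. Let
$\varepsilon$ be its composite with $\rho$. This sends $z_n(v)$ to $v$ in
the $n$th summand, which identifies $Z$. An element of $A\cap B_0$ has
trivial image in $V\times\Gamma_0$, so it comes both from $\cA$ and from
$\cB$. The composite of $\rho$ with $\bar\cA\to G$ therefore fixes it and
also sends it into $Z$. This proves (a).

The element $\varepsilon(\gamma\cdot x)$ is the label of $x\in\cH_i$ at
the point $(\gamma_*^{-1}o,\kappa_i(\gamma_i^{-1}))$. For a generator $x$
this is either zero or $z_{1+j'+j}(\pi T^ju)$, where $j'\leq Kr$, and
$j\leq Kr^{q_i}$ by \eqref{eq:depth}. It is a term of level $0$ if $u$ is
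one of the $e_k$, and of level $i$ otherwise, by \eqref{eq:binomial}. An
element of $\cM_0$ of length $r$ is a product of at most $r$ elements
$(\gamma\cdot x)^{\pm1}$ with $|\gamma|\leq r$. This proves (b).

For (c) we may assume $n\geq2$. In $H_i$, the element
$b=b_1^+(u_{v,i})(X,[1])^N$ has length at most $KN$. It is supported on
$X\times[1]$, and on $X\times[1^n0]$ it has the label
$z=z_n(\pi T^{n-1}u_{v,i}^N)$. So $b'=(1,g_0^{2-n})\cdot b$ is supported
on $X\times[1]$, has the label $z$ on $X\times[110]$, and has length at
most $K(N+n^{1/q_i})$ in $G$. Fix $h\in V$ that maps $[110]$ onto
$[110]\cup[00]$ and fixes the rest of $[1]$ pointwise. Then
$((1,h)\cdot b')\,b'^{-1}=z(X,[00])$. The constant $z(X,X)$ is a product
of four conjugates of this by fixed elements of $V$.
\end{proof}

\subsection{Absorbing $\Z^p$}

Call an isomorphism $\theta:\cM\to\cM'$ between $\Gamma$-groups, not
necessarily equivariant, \emph{bounded} if
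$\{\gamma^{-1}\theta(\gamma x):\gamma\in\Gamma\}$ is finite for each $x$,
and the same holds for $\theta^{-1}$. It suffices to check this on
generators of the $\Gamma$-groups. If the semidirect products are
finitely generated, then $m\gamma\mapsto\theta(m)\gamma$ is a bi-Lipschitz
bijection $\cM\rtimes\Gamma\to\cM'\rtimes\Gamma$. Indeed, it commutes with
right multiplication by $\Gamma$, and it turns right multiplication by
$x\in\cM$ into right multiplication by $\gamma^{-1}\theta(\gamma x)$.

\begin{prop}\label{prop:absorb}
$G$ is bi-Lipschitz equivalent to $G\times\Z^p$.
\end{prop}

\begin{proof}
Let $\varepsilon_1:\cM_0\to Z_1$ be the first component of $\varepsilon$.
There are only finitely many terms of index $1$, so $\varepsilon_1$ takes
finitely many values on each $\Gamma$-orbit. Hence the isomorphism
$\cM_0\to\cM_0/Z_1\times Z_1$ given by the quotient map and
$\varepsilon_1$ is bounded, and $G$ is bi-Lipschitz equivalent to
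$G_0/Z_1\times\Z^p$. Since $G_1\cong G$, it remains to find a bounded
isomorphism $\cM_0/Z_1\to\cM_1$.

All the constants of $O_s$ are central in $G_s$, those coming from $U_0'$
being trivial. So $G_s$ is unchanged if, in the definition of $O_s$, we
make all the labels $z_n$ central in $L$. Let $\cO_s$ be the resulting
version of $\cH_{w+1}$. Now $L$ has a cofinal subgroup
$z_1(\Z^p\times\Z^p)\times L'$, where $L'$ is the invariant subgroup
generated by the $z_n$ with $n\neq1$, the labels with sign $+$ and
$n\geq2$, and the labels with sign $-$ and $n\leq0$. Thus
\[
\hat L=M\times M\times\hat{L'},
\]
where $M$ is the group of locally constant functions $X\times X\to\Z^p$.
The first copy of $M$ comes from $U_0$ and the second from $U_0'$.

Let $M_1$ and $M_2$ consist of the functions that depend only on the
first and only on the second variable respectively. Their intersection,
in the first copy of $M$, is $Z_1$. Splitting the families
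\eqref{eq:killed} into parts gives
\begin{align*}
\cO_0/Z_1&=M/Z_1\times M/(M_1+M_2)\times\mathcal R,\\
\cO_1&=M/M_2\times M/M_1\times\mathcal R.
\end{align*}
In both lines $\mathcal R$ is the quotient of $\hat{L'}$ by the normal
closure of the elements $b_0^-(v)(X,J)$, $b_2^+(v')(X,J)$,
$a_2^+(v')(I,X)$ and $a_0^-(v')(I,X)$.

For $f\in M$ put $f^\circ(x,y)=f(o,y)$. This is a projection onto $M_2$
that maps $M_1$ onto $M_1\cap M_2$. So the formulas
\[
\theta(f,g,r)=(f,\ g-g^\circ+f^\circ,\ r),\qquad
\theta^{-1}(f,g,r)=(f-f^\circ+g^\circ,\ g,\ r)
\]
give well defined, mutually inverse isomorphisms between $\cO_0/Z_1$ and
$\cO_1$. Conjugating by an element of $V\times V$ just replaces $o$ by
another point, and a locally constant function has only finitely many
slices $f(x,\cdot)$. So $\theta$ is bounded. If $f\in M_1$, then
$\theta(f,0,r)=(f,0,r)$. Hence $\theta$ sends each element
$a_n^\pm(v)(I,X)$ with $v\in U_0$ to the element of the same name.

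The presentations of $\cM_0/Z_1$ and $\cM_1$ differ only in that one uses
$\cO_0/Z_1$ where the other uses $\cO_1$. Put
$\bar\gamma=(\gamma_*,\gamma_{w+1})\in V\times V$, and define
\[
\Theta(\gamma\cdot x)=
\begin{cases}
\gamma\cdot x&\text{if $x\in\cH_i$ with $i\leq w$,}\\
\gamma\cdot\bigl(\bar\gamma^{-1}\theta(\bar\gamma x)\bigr)
 &\text{if $x\in\cO_0/Z_1$.}
\end{cases}
\]
This respects the actions of $V\times V$. It respects (G1), (G2) and (G4)
by the last sentence of the previous paragraph. It respects (G3) because
$B_0$ and $B_1$ commute with the whole of $\cO_1$, and their subgroups $V$
are killed by $\gamma\mapsto\bar\gamma$. The same construction applied to
$\theta^{-1}$ gives an inverse, and $\Theta$ is bounded because $\theta$
is.
\end{proof}

\subsection{From quasi-isometries to linear maps}

Put $P=G\times\Z^k$. From now on we include $Z_0=\Z^k$ as a summand of
$Z$, and we count its basis vectors and their negatives as terms of level
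$0$ and index $0$.

Multiplication by a central element is an isometry at finite distance from
the identity. The next lemma will show that its conjugate by a
quasi-isometry keeps most of $Z$ close to $Z$. The bound does not depend on
the distance from the identity.

\begin{lemma}\label{lem:tail}
For every $K$ there is a $K'$ with the following property. Let
$\phi:P\to P$ be $K$-Lipschitz, at most $K$-to-one, and at finite distance
from the identity. Then for every F\o lner sequence $(\Phi_j)$ in $Z$ and
every $s\geq0$,
\[
\limsup_{j\to\infty}
\frac{\#\{y\in\Phi_j:d(\phi(y),Z)>s\}}{\#\Phi_j}\leq K'e^{-s/K'}.
\]
\end{lemma}

\begin{proof}
By (G4), $P$ is a multiple HNN extension in which the stable letters are
the basis of $\Lambda$, and they centralize
$E=\langle A,\Lambda',Z_0\rangle$. The same holds with $\Lambda'$ and
$E'=\langle B_0,\Lambda,Z_0\rangle$. The endomorphism of $P$ that kills
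$\Lambda'$ and fixes the other generators fixes $E'$ and maps $E$ into
$AZ_0$. The one that kills $\Lambda$ fixes $E$ and maps $E'$ into
$B_0Z_0$. So $E\cap E'=Z$, by Lemma~\ref{lem:centre}(a). A nonempty
intersection $Eg\cap E'g'$ is therefore a coset of $Z$. Hence there is an
$R=R(K)$ such that any point within $2K$ of both $E$ and $E'$ is within
$R$ of $Z$.

Let $\beta:\Z\to\Lambda$ and $\beta':\Z\to\Lambda'$ be geodesics with
$\beta(0)=\beta'(0)=1$, and call $\{\beta(m)\beta'(m'):m,m'\in\Z\}$ a
\emph{plane}. We claim that for each $y\in Z$, every plane contains an
element $g$ with
\begin{equation}\label{eq:cross}
d(\phi(yg),Z)\leq R.
\end{equation}
Map $P$ to the Bass--Serre tree of the first splitting by the orbit map
of the base vertex, and project to the line traced by $\beta$. This gives
a $1$-Lipschitz map $\xi:P\to\Z$ with $\xi(y\beta(m)\beta'(m'))=m$. Any
edge path from $\{\xi\leq0\}$ to $\{\xi\geq1\}$ meets $E$. Define $\xi'$
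in the same way from the second splitting. The map
\[
(m,m')\mapsto(\xi,\xi')\bigl(\phi(y\beta(m)\beta'(m'))\bigr)
\]
is at finite distance from the identity of $\Z^2$. Cut each unit square
into two triangles and extend the map affinely over them. The extension is
onto, since it has degree one, so the image of some triangle contains
$(\frac12,\frac12)$. If $g$ corresponds to a vertex of this triangle, then
$\phi(yg)$ is within $2K$ of both $E$ and $E'$. This proves the claim.

Suppose $d(\phi(y),Z)>s$. Then every $g$ satisfying \eqref{eq:cross} has
$|g|\geq(s-R)/K$. Choose $\beta$ and $\beta'$ independently and uniformly
at random. A given $g\in\Lambda\times\Lambda'$ lies in the resulting plane
with probability at most $\frac94\,3^{-|g|}$. So at least
$\frac49\,3^{(s-R)/K}$ elements $g\in\Lambda\times\Lambda'$ satisfy
\eqref{eq:cross}.

The retraction $P\to\Lambda\times\Lambda'$ is $1$-Lipschitz and kills $Z$.
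So distinct pairs $(y,g)$ give distinct points $yg$, and \eqref{eq:cross}
implies $|g|\leq R+\sup_xd(\phi(x),x)$. Consequently there is a finite set
$W\subseteq Z$, depending on $\phi$, such that \eqref{eq:cross} implies
$d(\phi(yg),y+W)\leq R$. The number of pairs $(y,g)$ with $y\in\Phi_j$
that satisfy \eqref{eq:cross} is therefore at most
\[
K\cdot\#\{x\in P:|x|\leq R\}\cdot\#(\Phi_j+W).
\]
Since $\#(\Phi_j+W)/\#\Phi_j\to1$, comparing the two counts proves the
lemma.
\end{proof}

For $a\geq0$, let $Y_a$ be the completion of $Z\otimes\R$ in the norm
\[
\Bigl\|\sum_nz_n(v_n)\Bigr\|_a=|v_0|_1+\sum_{n\geq1}n^{-a}|v_n|_1,
\]
where $z_0(v_0)$ is the component in $Z_0$. Lemma~\ref{lem:centre}(b)
gives
\begin{equation}\label{eq:lower}
\|z\|_w\leq K|z|\qquad(z\in Z).
\end{equation}
Lemma~\ref{lem:centre}(c) with $i=w$ shows that, on each finitely
generated subgroup of $Z$,
\begin{equation}\label{eq:upper}
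|z|\leq K\|z\|_w+O(1),
\end{equation}
where only the additive constant depends on the subgroup. Put
$P'=G\times\Z^l$, and define $Z'$ and $Y_a'$ in the same way.

\begin{prop}\label{prop:linear}
Suppose $P\sim P'$. Then there are mutually inverse bounded operators
$D:Y_w\to Y_w'$ and $D':Y_w'\to Y_w$, and a constant $K$, with the
following property. For each $z\in Z$, the vector $Dz$ is the expectation
of a random element $\alpha(z)\in Z'$ such that
\[
|\alpha(z)|\leq K|z|+\tau,\qquad\text{where }\Pr(\tau>s)\leq Ke^{-s/K}.
\]
The same holds for $D'$.
\end{prop}

\begin{proof}
Fix $K_0$ so large that the space $\Sigma$ of pairs $\omega=(f,h)$ of
$K_0$-Lipschitz maps $f:P\to P'$ and $h:P'\to P$, with $hf$ and $fh$
within $K_0$ of the identity, is nonempty. Give it the topology of
pointwise convergence. The group $Z\times Z'$ acts by
\[
(z,z')\cdot(f,h)=\bigl(z'^{-1}f(z\,\cdot),\ z^{-1}h(z'\,\cdot)\bigr),
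\]
and each factor acts freely and properly. The functions
$\delta(\omega)=d(f(1),Z')$ and $\delta'(\omega)=d(h(1),Z)$ are locally
constant and proper on $\Sigma/Z'$ and $\Sigma/Z$ respectively. For
$z\in Z$ and $z'\in Z'$, the maps $f(h(\cdot)z)$ and $h(f(\cdot)z')$
satisfy the hypotheses of Lemma~\ref{lem:tail}, with a constant that
depends only on $K_0$ and the groups.

We first construct an invariant measure. Fix $(f,h)\in\Sigma$. For
$y\in Z'$, put $\omega_y=(f(h(y)\,\cdot),\,h(y)^{-1}h)$. Then
$\delta(\omega_y)\leq K_0$ and $\delta(z\omega_y)=d(f(h(y)z),Z')$. Let
$\mu_0$ be a weak limit of the distributions of $\omega_y$ in
$\Sigma/Z'$, with $y$ uniform in the sets of a F\o lner sequence. By
Lemma~\ref{lem:tail}, every $Z$-translate of $\mu_0$ gives mass at most
$Ke^{-s/K}$ to $\{\delta>s\}$. Averaging these translates over F\o lner
sets in $Z$ and taking a weak limit gives a $Z$-invariant probability
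measure with the same bound. Some ergodic component $\mu$ has a finite
exponential moment of $\delta$, and so satisfies
\begin{equation}\label{eq:mu}
\mu\{\delta>s\}\leq Ke^{-s/K}.
\end{equation}

Lift $\mu$ to an ergodic $Z\times Z'$-invariant Radon measure $\nu$ on
$\Sigma$. Let $\mu'$ be the corresponding measure on $\Sigma/Z$, which is
ergodic for $Z'$. For fixed $g\in P'$, the map
$(f,h)\mapsto(g^{-1}f,h(g\,\cdot))$ commutes with $Z\times Z'$ and changes
$\delta$ by a bounded amount. After applying such a map we may assume that
$\nu(S)>0$, where $S=\{f(1)=1,\ h(1)=g_1\}$ for some $g_1\in P$. The set
$S$ injects into both quotients.

We claim that $\mu'$ is finite and satisfies the analogue of
\eqref{eq:mu}. Fix $z'\in Z'$. The function
$\eta(\omega)=d(h(f(1)z'),Z)$ is defined on $\Sigma/Z'$, and
$\eta(z\omega)=d(h(f(z)z'),Z)$. So Lemma~\ref{lem:tail}, the invariance of
$\mu$ and Fatou's lemma give $\mu\{\eta>s\}\leq Ke^{-s/K}$. On $S$ we have
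$\eta(\omega)=\delta'(z'\omega)$. Hence
\[
\mu'\{\omega\in S:\delta'(z'\omega)\leq s\}\geq\mu'(S)-Ke^{-s/K}
\]
for every $z'$. Average over F\o lner sets in $Z'$. By the mean ergodic
theorem the left side tends to
$\mu'(S)\,\mu'\{\delta'\leq s\}/\mu'(\Sigma/Z)$, which is to be read as
zero if $\mu'$ is infinite. The claim follows.

Choose a shortest representative of each coset of $Z'$ in $P'$. For
$z\in Z$, write $f(z)$ as $\tilde f(z)\in Z'$ times a representative, and
put $\alpha(z)=\tilde f(z)-\tilde f(1)$. This is a cocycle for the action
of $Z$ on $\Sigma/Z'$, and
\[
|\alpha(z)|\leq K_0|z|+\delta(\omega)+\delta(z\omega).
\]
By \eqref{eq:mu}, this is a bound of the required form. Put
$Dz=\int\alpha(z)\,d\mu\in Y_w'$. The map $D$ is additive. By
\eqref{eq:lower} and \eqref{eq:upper} we have
$\|D(Nz)\|_w\leq KN\|z\|_w+O(1)$ as $N\to\infty$, so $D$ extends to a
bounded operator. Define $\alpha'$ and $D'$ in the same way from $h$ and
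the normalization of $\mu'$.

It remains to show that $D'D$ is the identity; the argument for $DD'$ is
symmetric. By the mean ergodic theorem, $\alpha(Nz)/N$ converges in
$L^1(\mu;Y_w')$. By the cocycle identity, translating $\alpha(Nz)$ by a
fixed element of $Z$ changes it by a function whose $L^1$-norm is bounded
independently of $N$. So the limit is $Z$-invariant, and equals $Dz$. The
same holds for $\alpha'$.

Let $v\in Z'\otimes\mathbb Q$, and let $N$ run over the positive integers
with $Nv\in Z'$. Then
\begin{equation}\label{eq:word}
\limsup_{N\to\infty}\frac1N\int|\alpha(Nz)-Nv|\,d\mu\leq K\|Dz-v\|_w.
\end{equation}
To see this, write $\alpha(z)$ as a function with finite range plus a
remainder whose word length has arbitrarily small integral. The element
$\alpha(Nz)$ is a sum of $N$ translates of $\alpha(z)$. The first parts,
together with $Nv$, lie in one finitely generated subgroup, so
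\eqref{eq:upper} applies to their sum minus $Nv$. The remainders make an
arbitrarily small contribution to the average in word length, and hence
also in norm, by \eqref{eq:lower}. This gives \eqref{eq:word}.

On $S$, comparing $h(f(Nz))$ with $h(Nv)$ gives
\[
|Nz-\alpha'(Nv)|\leq K_0|\alpha(Nz)-Nv|+K_0\,\delta(Nz\cdot\omega)
+\delta'(Nv\cdot\omega)+O(1).
\]
The last three terms have bounded integrals over $S$. Integrating,
dividing by $N$, and using \eqref{eq:lower} and \eqref{eq:word}, we get
$\|z-D'v\|_w\leq K\|Dz-v\|_w$. Letting $v$ tend to $Dz$ gives $D'Dz=z$.
\end{proof}

\subsection{The index}

Write $D$ as a matrix of blocks $D_{mn}:Z_n\otimes\R\to Z_m'\otimes\R$.
For $m,n\geq1$ these are $p\times p$ matrices. We now show that they are
asymptotically scalar.

\begin{lemma}\label{lem:scalar}
$D$ restricts to an isomorphism $Y_1\to Y_1'$. Moreover, if
$d_{mn}=\frac1p\operatorname{tr}D_{mn}$, then
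\[
\sum_{m\geq1}\frac nm\,|D_{mn}-d_{mn}I_p|_1\to0\qquad(n\to\infty).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:centre}(b), $\|z'\|_0$ is bounded by a polynomial in
$|z'|$ for $z'\in Z'$. So each column of $D$ has finite $\|\cdot\|_0$-norm.

Let $0\leq i<w$ and $v\in S_i$, and let $n$ be large. Put
$N=\lceil n^{1/q_i}\rceil$ and $z=z_n\bigl(N\binom{n-1}iv\bigr)$, so that
$|z|\leq KN$ by Lemma~\ref{lem:centre}(c). Apply
Proposition~\ref{prop:linear} to $z$. On the event $\tau>N$ we have
$|\alpha(z)|\leq K\tau$. So this event contributes to $Dz$ a vector whose
$\|\cdot\|_0$-norm is bounded independently of $n$. On the event
$\tau\leq N$, the element $\alpha(z)$ is a sum of at most $KN$ terms, and
those of level greater than $i$ have index at most $KN^{q_i-1}=o(n)$.

For $i=0$, dividing by $N$ gives the first of the estimates
\begin{equation}\label{eq:columns}
\sum_{m\geq n}|D_{mn}|_1\leq K,\qquad
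n^w|D_{0n}|_1+\sum_{m\geq1}\Bigl(\frac nm\Bigr)^w|D_{mn}|_1\leq K.
\end{equation}
The second expresses the boundedness of $D$ on $Y_w$. Using the first for
$m\geq n$ and the second for $m<n$, we see that $D$ is bounded from $Y_1$
to $Y_1'$. The same applies to $D'$, so $D:Y_1\to Y_1'$ is an isomorphism.
It also follows from \eqref{eq:columns} that, for $\lambda>1$, the indices
$m\notin[n/\lambda,\lambda n]$ contribute at most $K/\lambda$ to the sum
in the statement.

Now fix $\lambda$, and let $1\leq i\leq p+1$, so that $S_i=\{v\}$. The
coefficient of a term of level $i$ lies on the line $\R v$. That of a term
of lower level and index at most $\lambda n$ has size $O(n^{i-1})$.
Dividing by $N\binom{n-1}i$, we obtain
\[
\sum_{n/\lambda\leq m\leq\lambda n}\operatorname{dist}(D_{mn}v,\R v)=O(1/n).
\]
A $p\times p$ matrix that preserves the lines through $e_1,\dots,e_p$ and
their sum is scalar. So the seminorm
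$Q\mapsto\sum_v\operatorname{dist}(Qv,\R v)$, summed over these $p+1$
vectors, dominates a positive multiple of
$|Q-\frac1p(\operatorname{tr}Q)I_p|_1$. Hence the indices
$m\in[n/\lambda,\lambda n]$ contribute $O(1/n)$ to the sum in the
statement. Let $n\to\infty$, and then $\lambda\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $G$ is finitely presented, and Proposition~\ref{prop:absorb}
gives the bi-Lipschitz equivalence.

Suppose $G\times\Z^k\sim G\times\Z^l$. Let $Y$ be the space of real
sequences $(t_n)_{n\geq1}$ with norm $\sum_n|t_n|/n$, so that
$Y_1=\R^k\oplus Y^p$ and $Y_1'=\R^l\oplus Y^p$. Since $D:Y_1\to Y_1'$ is an
isomorphism, $(D_{mn})_{m,n\geq1}$ is a Fredholm operator on $Y^p$ of
index $l-k$. An operator on a weighted $\ell^1$-space is compact if its
normalized columns tend to zero in norm. So by Lemma~\ref{lem:scalar} this
Fredholm operator is a compact perturbation of $(d_{mn}I_p)$, which
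therefore also has index $l-k$. But $(d_{mn}I_p)$ is the direct sum of $p$
copies of the operator $(d_{mn})$ on $Y$, so its index is divisible
by~$p$.
\end{proof}

\section{Corollaries}

The case $p=1$ shows that the property Bridson asked about does occur
among finitely presented groups. Only Proposition~\ref{prop:absorb} is
needed for this.

\begin{cor}
There is a finitely presented group that is bi-Lipschitz equivalent to its
direct product with $\Z$.
\end{cor}

The case $p=2$ answers the first two test problems.

\begin{cor}\label{cor:kaplansky}
There are finitely presented groups $G\not\sim H$ such that
\[
H=G\times\Z,\qquad G\sim H\times\Z,\qquad G\times G\sim H\times H.
\]
Both quasi-isometries can be taken to be bi-Lipschitz bijections.
\end{cor}

\begin{proof}
Take $G$ from Theorem~\ref{thm:main} with $p=2$, so that
$G\not\sim H=G\times\Z$. Then $H\times\Z=G\times\Z^2$ and
$H\times H\cong G\times(G\times\Z^2)$, and $G\times\Z^2$ is bi-Lipschitz
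equivalent to $G$.
\end{proof}

\section{Variants}

Let $G$ be the group of Section~\ref{sec:main} for an arbitrary $p$. Its
direct powers have the same period, which gives a version of
Corollary~\ref{cor:kaplansky} for every exponent.

\begin{thm}
For $r\geq1$, we have $G^r\times\Z^k\sim G^r\times\Z^l$ if and only if
$k\equiv l\pmod p$. In particular, if $H=G\times\Z$, then $G^r\sim H^r$ if
and only if $p$ divides $r$.
\end{thm}

\begin{proof}
Sufficiency follows from Proposition~\ref{prop:absorb}. For necessity, take
$P=G^r\times\Z^k$, so that $Z_n=(\Z^p)^r$ for $n\geq1$, and apply
Lemma~\ref{lem:centre} in each factor.

In Lemma~\ref{lem:tail} there are now $2r$ splittings, two from each factor,
and their edge groups intersect in $Z$. Replace planes by products of $2r$
geodesics, triangles by simplices in a triangulation of the unit cubes of
$\R^{2r}$, the distance $2K$ by $2rK$, and $\frac94$ by $(\frac32)^{2r}$.
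The proof is otherwise unchanged, and so is that of
Proposition~\ref{prop:linear}.

In Lemma~\ref{lem:scalar}, a term of level $i$ with $S_i=\{v\}$ now has its
coefficient in $(\R v)^r$. So the estimates hold for each of the $r^2$
blocks of size $p\times p$ in $D_{mn}$. Up to a compact perturbation,
$(D_{mn})_{m,n\geq1}$ is then the direct sum of $p$ copies of an operator on
$Y^r$, and again $p$ divides $l-k$.
\end{proof}

\end{document}
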